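# From the randomly forced Boltzmann equation to the stochastic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-dimensional stochastic incompressible Navier–Stokes–Fourier system from the Boltzmann equation in rapidly decorrelating random fields. The result is global in time and requires no smallness, regularity or preparation of the initial fluctuation. It covers hard spheres, and it yields additive, multiplicative and transport noise. The limits are martingale solutions satisfying a pathwise Leray energy inequality. The limit equation depends on the ratio of the correlation time to the Knudsen number. Unless this ratio tends to infinity, it contains an explicit extra drift caused by the radiation of sound.

## 1. Introduction and results

### 1.1 Previous work

Debussche, De Moor and Vovelle [DDV] derived a nonlinear stochastic diffusion equation from a randomly perturbed radiative transfer equation. They presented this as a first step towards diffusion approximation for nonlinear kinetic equations. The central such equation is Boltzmann's. Punshon-Smith and Smith [PS] asked which of the noises used in fluid mechanics can be obtained from it.

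The best previous results are of three kinds.

* **Kinetic limits without noise.** Following the programme of [BGL], Golse and Saint-Raymond [GS1, GS2] proved that the renormalized solutions of [DL] converge to Leray solutions. Levermore and Masmoudi [LM] included soft potentials. A deterministic force is treated perturbatively in [BDV]. Self-consistent electromagnetic fields are treated in [AS], conditionally on existence.
* **Kinetic equations with noise.** The diffusion approximation theorems [DV1, DDV, DV2, DRV] concern simpler kinetic models and have scalar limits. For the randomly forced Boltzmann equation, [PS] proves existence at fixed Knudsen number, for bounded integrable kernels. For thermal noise, Wu [W] proves convergence of Hamiltonians, but not of solutions.
* **Limits between fluid models.** Transport noise is derived in [DP, DHM] from models that are already incompressible. A low Mach number limit with white noise is proved in [BFH].

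To my knowledge, convergence of solutions of the nonlinear Boltzmann equation to a stochastic Navier–Stokes equation has not been proved before, even for small data or additive noise.

### 1.2 The model

For $x,v\in\mathbb R^3$ consider
$$
\partial_tF+\Big(\frac v\varepsilon+\frac a{\sqrt\tau}\Big)\cdot\nabla_xF+\frac{\varepsilon e+v\times b}{\sqrt\tau}\cdot\nabla_vF
=\frac1{\varepsilon^2}\iint(F'F'_*-FF_*)B(v-v_*,\omega)\,dv_*d\omega .\tag{1}
$$
Here $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. The Knudsen and Mach numbers are $\varepsilon$. The random fields are a Lorentz force $(e,b)$ and an advecting wind $a$, with correlation time $\tau$. We make three assumptions.

**(B)** The kernel $B(z,\omega)$ depends only on $|z|$ and $|z\cdot\omega|$, and almost everywhere
$$0<B\le C(1+|z|)\frac{|z\cdot\omega|}{|z|},\qquad \int_{S^2}B\,d\omega\ge\frac{|z|}{C(1+|z|)}.$$
This includes hard spheres and hard cutoff potentials, as in [GS2].

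**(N)** The fields are $m=(a,b,e)=\sum_{k\ge1}z_k(X_{t/\tau})\,m_k(x)$, where $m_k=(a_k,b_k,e_k)$, $\operatorname{div}a_k=0$ and $\sum_k\|m_k\|_{H^4}<\infty$. The process $X$ is a stationary Markov jump process with bounded rates, generator $\mathcal G$, semigroup $p_r$ and invariant law $\pi$. We assume
$$\|p_rf-\pi(f)\|_\infty\le C\exp(-r/C)\|f\|_\infty,\qquad |z_k|\le1,\qquad\pi(z_k)=0.$$
Examples are irreducible finite chains and fields resampled at Poisson times.

**(S)** As $\varepsilon\to0$ we have $\tau\to0$, the ratio $\alpha:=\varepsilon/\sqrt\tau$ stays bounded, and $\tau/\varepsilon\to\lambda\in[0,\infty]$.

Thus the correlation time may be as short as the mean free time $\varepsilon^2$, which is the scaling of [DDV].

Let $M=(2\pi)^{-3/2}\exp(-|v|^2/2)$, $\langle f\rangle=\int fM\,dv$ and $\|f\|_M^2=\langle f^2\rangle$. Let $\langle\!\langle\cdot\rangle\!\rangle$ denote integration against $d\mu=BMM_*\,dv\,dv_*d\omega$. Put
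$$[f]=f'+f'_*-f-f_*,\qquad\{f\}=f'f_*'-ff_*,$$
$$G=F/M,\qquad g=\tfrac2\varepsilon(\sqrt G-1),\qquad q=\tfrac2{\varepsilon^2}\{\sqrt G\},$$
$$\eta=\varepsilon^{-2}\langle G\log G-G+1\rangle,\quad D=\langle\!\langle q^2\rangle\!\rangle^{1/2},\quad\mathcal H(t)=\int\eta\,dx,\quad\mathcal D(t)=\tfrac14\int D^2dx,$$
$$\mathcal T=\varepsilon\partial_t+(v+\alpha a)\cdot\nabla_x+\alpha(\varepsilon e+v\times b)\cdot\nabla_v,\qquad\mathcal C(G)=\iint\{G\}BM_*\,dv_*d\omega.$$

A *renormalized solution* is a nonnegative $F\in C([0,\infty);L^1_{loc})$ with the following properties. The function $\mathcal H$ is locally bounded. For every $\beta\in C^1([0,\infty))$ with compactly supported derivative,
$$\mathcal T\beta(G)=\beta'(G)\big(\varepsilon\alpha\,e\cdot v\,G+\varepsilon^{-1}\mathcal C(G)\big)\tag2$$
in distributions. For every $t$,
$$\mathcal H(t)+\int_0^t\mathcal D\le\mathcal H(0)+\frac1{\varepsilon\sqrt\tau}\int_0^t\!\!\int\langle e\cdot v\,(G-1)\rangle\,dx\,ds.\tag3$$
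The usual entropy inequality implies (3). No local conservation law is assumed. A random solution is *adapted* if it is adapted to a filtration for which $X^\varepsilon_t:=X_{t/\tau}$ is Markov.

### 1.3 The limit equation

Let $\mathcal N=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$, let $\Pi$ be the orthogonal projection onto $\mathcal N$ in $L^2(Mdv)$, and put $f^\perp=f-\Pi f$. We identify
$$U=\rho+u\cdot v+\tfrac12\theta(|v|^2-3)$$
with $(\rho,u,\theta)$, and $e_k$ with $e_k\cdot v$. The scalar product and norm of $L^2(\mathbb R^3;\mathcal N)$ are $(\cdot,\cdot)$ and $\|\cdot\|$.

The acoustic operator
$$AU=\Pi(v\cdot\nabla U)=\big(\operatorname{div}u,\ \nabla(\rho+\theta),\ \tfrac23\operatorname{div}u\big)$$
is skew-adjoint. Its symbol has eigenvalues $0$ and $\pm ic_0|\xi|$, where $c_0=\sqrt{5/3}$. Let $P$ be the orthogonal projection onto $\ker A=\{\operatorname{div}u=0,\ \rho+\theta=0\}$, and let $Q=I-P$. Put $S(s)=\exp(-sA)$ and $S(\infty)=P$.

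The noise acts through
$$\sigma_k(U)=K_kU+e_k,\qquad K_kU=(-a_k\cdot\nabla\rho,\ -a_k\cdot\nabla u+u\times b_k,\ -a_k\cdot\nabla\theta).$$
Each $K_k$ is skew-symmetric. Define
$$c_{kl}(r)=\mathbb E\,z_k(X_r)z_l(X_0),\qquad\Gamma_{kl}=\int_0^\infty(c_{kl}+c_{lk})\,dr,$$
$$\mathcal I_\lambda(V)=\sum_{k,l}\int_0^\infty c_{kl}(r)\,PK_kS(\lambda r)\sigma_l(V)\,dr .$$

Let $Lf=-\iint[f]BM_*\,dv_*d\omega$ be the linearized collision operator, and set
$$\mathcal B(U,\zeta)=\tfrac12\int\langle U^2(v\cdot\nabla\zeta)^\perp\rangle dx,\qquad
\mathcal E(U,\zeta)=\int\langle(v\cdot\nabla U)^\perp L^{-1}(v\cdot\nabla\zeta)^\perp\rangle dx.$$
When $U$ is only in $L^2$, we define $\mathcal E$ by integration by parts. For $V=(-\theta,u,\theta)$ and $\zeta=(-\tilde\theta,\tilde u,\tilde\theta)$ in $\ker A$, Gaussian integration and rotation invariance give the classical formulas
$$\mathcal B(V,\zeta)=\int u\otimes u:\nabla\tilde u+\tfrac52\theta u\cdot\nabla\tilde\theta,\qquad\mathcal E(V,\zeta)=\int\nu\nabla u:\nabla\tilde u+\tfrac52\kappa\nabla\theta\cdot\nabla\tilde\theta.$$
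Here $\nu,\kappa>0$ are the usual viscosity and heat conductivity [GS2].

### 1.4 Results

**Theorem 1.** Assume (B) and (N). For all $\varepsilon,\tau>0$ and every initial datum with $\mathcal H(0)<\infty$, equation (1) has a global adapted renormalized solution.

**Theorem 2 (main theorem).** Assume (B), (N) and (S). Let $F^\varepsilon$ be any adapted renormalized solutions, with deterministic data such that
$$\mathcal H^\varepsilon(0)\to E_0<\infty,\qquad \Pi g^\varepsilon(0)\rightharpoonup U_0\ \text{ in }L^2.$$
Fix $T<\infty$. Every sequence $\varepsilon\to0$ has a subsequence along which, jointly in law,
$$\frac{F^\varepsilon-M}{\varepsilon M}\to V\ \text{ in }L^1_{loc}\big([0,T]\times\mathbb R^3;L^1((1+|v|^2)Mdv)\big),\qquad\frac1{\sqrt\tau}\int_0^\cdot z_k(X^\varepsilon_s)ds\to W_k\ \text{ in }C[0,T].$$
The limit has the following properties.

1. The $W_k$ are Brownian motions with covariance $\Gamma$ for the filtration of $(V,W)$.
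2. $V=PV$ is weakly continuous in $L^2$, and $\mathbb E\big(\sup_t\|V\|^2+\int_0^T\|\nabla V\|^2\big)^2<\infty$.
3. For every $\zeta=P\zeta\in H^5$,
$$(V(t),\zeta)=(U_0,\zeta)+\int_0^t\big(\mathcal B(V,\zeta)-\mathcal E(V,\zeta)+(\mathcal I_\lambda(V),\zeta)\big)ds+\sum_k\int_0^t(\sigma_k(V),\zeta)\,dW_k.\tag4$$
4. Almost surely, for all $t\le T$,
$$\begin{aligned}\tfrac12\|V(t)\|^2+\int_0^t\mathcal E(V,V)\le{}&E_0-\tfrac12\|QU_0\|^2+\sum_k\int_0^t(e_k,V)\,dW_k\\&+\int_0^t\Big((\mathcal I_\lambda(V),V)+\tfrac12\sum_{k,l}\Gamma_{kl}(P\sigma_k(V),P\sigma_l(V))\Big)ds.\end{aligned}\tag5$$

If $E_0=\frac12\|U_0\|^2$, then (5) is exactly Leray's inequality for (4). This holds, for example, for local Maxwellians with parameters $(1+\varepsilon\rho_0,\varepsilon u_0,1+\varepsilon\theta_0)$, where $\rho_0,\theta_0\in L^2\cap L^\infty$ and $u_0\in L^2$ are arbitrary.

**Corollary 3.** Suppose $E_0=\frac12\|U_0\|^2$. Let $\tilde V=P\tilde V$ be an adapted solution of (4), with the same $W$, up to a stopping time. If its paths lie in $L^\infty_tL^2_x\cap L^2_tH^1_x\cap L^4_tL^6_x$, then $V=\tilde V$ up to that time.

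**The equation in components.** Suppose $X$ is reversible, so that $c_{kl}=c_{lk}$. Let $\mathbb P$ be the Leray projection, $\mathbb Q=I-\mathbb P$ and $K_ku=-a_k\cdot\nabla u+u\times b_k$. Split $S=P+QS$ in $\mathcal I_\lambda$.

The first part is the Itô–Stratonovich correction. In the second, $Q\sigma_l(V)=(0,\mathbb Q(K_lu+e_l),0)$, and $S(s)$ multiplies this velocity by $\cos(c_0s|\nabla|)$. The scalar components created by $S(s)$ satisfy $2\rho=3\theta$. The operator $K_k$ preserves this relation, and $P$ annihilates such components. Hence (4) reads
$$\begin{aligned}
du+\mathbb P(u\cdot\nabla u)\,dt&=\nu\Delta u\,dt+\sum_k\mathbb P(e_k+u\times b_k-a_k\cdot\nabla u)\circ dW_k+\mathcal R_\lambda(u)\,dt,\\
d\theta+u\cdot\nabla\theta\,dt&=\kappa\Delta\theta\,dt-\sum_ka_k\cdot\nabla\theta\circ dW_k,
\end{aligned}$$
where $\mathcal R_\infty=0$ and
$$\mathcal R_\lambda(u)=\sum_{k,l}\mathbb PK_k\Big(\int_0^\infty c_{kl}(r)\cos(\lambda c_0r|\nabla|)\,dr\Big)\mathbb Q(K_lu+e_l).$$

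If $a=b=0$, this is the standard system with additive noise, for every $\lambda$. If $\tau\gg\varepsilon$, it is the standard Stratonovich system. In the other cases the extra term is in general nonzero. For one mode with $b=e=0$ and $c_{11}(r)=\exp(-r)$,
$$(\mathcal R_\lambda(u),u)=-\big\|(1-\tfrac53\lambda^2\Delta)^{-1/2}\mathbb Q(a_1\cdot\nabla u)\big\|^2 .$$
The noise converts kinetic energy into sound, which escapes to infinity. In this sense the hydrodynamic and white-noise limits do not commute.

Kinetic forcing that is white in time, and the thermal noise of [W], are not covered here.

**Method.** Sections 2 and 3 are deterministic. They use the square-root fluctuation, relaxation estimate and flux decomposition of [GS2]. Nonlinear compactness comes from a direct $L^2$ argument along the true characteristics. It replaces the $L^1$ and hypoelliptic arguments of [GS2, AS] and needs no time regularity of the fields. Section 4 uses perturbed test functions [PSV, DV1], with correctors that contain the acoustic group. As in [DG], sound is removed by a Strichartz estimate. Section 5 proves Theorem 2 and Corollary 3, and Section 6 proves Theorem 1.

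## 2. The moment equation

In Sections 2 and 3, $m(t,x)$ is any measurable field that is uniformly bounded in $H^4_x$ and has $\operatorname{div}a=0$. We write $K=-a\cdot\nabla_x-(v\times b)\cdot\nabla_v$ and take $\varepsilon\le1$.

We use two classical facts (see [GS2, §2.3]). First, suppose $\phi(v,v_*,\omega)$ is symmetric in $(v,v_*)$ and odd under $(v,v_*)\leftrightarrow(v',v'_*)$. Then $\langle\!\langle f\phi\rangle\!\rangle=-\frac14\langle\!\langle[f]\phi\rangle\!\rangle$. In particular,
$$\langle fL\varphi\rangle=-\langle\!\langle\varphi[f]\rangle\!\rangle=\tfrac14\langle\!\langle[f][\varphi]\rangle\!\rangle.$$
Second, under (B), Grad's spectral gap gives $\|f^\perp\|_M^2\le C\langle\!\langle[f]^2\rangle\!\rangle$. Each $\varphi\perp\mathcal N$ has a unique preimage $\hat\varphi=L^{-1}\varphi\perp\mathcal N$, and $\langle\!\langle\hat\varphi^2\rangle\!\rangle\le C\|\varphi\|_M^2$.

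The definitions give
$$\varepsilon q=[g]+\tfrac\varepsilon2\{g\},\qquad \varepsilon^2g^2\log(2+G)\le C(G\log G-G+1).\tag6$$
Young's inequality $|y||G-1|\le(G\log G-G+1)+(\exp|y|-|y|-1)$ gives, for each $\delta>0$,
$$\langle|e||v||G-1|\rangle\le\delta\varepsilon^2\eta+C_\delta|e|^2.\tag7$$
Put $N=\|g\|_M$, $w=\min(g^2,|g|/\varepsilon)$ and $\Upsilon=\eta+D$. By (6), $N^2\le C\eta$.

**Lemma 4.** Pointwise in $(t,x)$,
$$\|g^\perp\|_M\le C\varepsilon(N^2+D),\qquad\|w\|_M\le C\Upsilon,\qquad\langle(1+|v|^2)g^2\rangle\le C\Upsilon.$$

*Proof.* The kernel $\tilde B=B/(1+\int B\,d\omega)\le B$ satisfies (B) and $\int\tilde B\,d\omega\le1$. Its spectral gap and the identity in (6) give the first bound, which is [GS2, Lemma 3.1].

Either $|g|\le2|\Pi g|$ or $|g|\le2|g^\perp|$. So $w\le4|\Pi g|^2+2|g^\perp|/\varepsilon$, which gives the second bound.

For the third, the region $1+|v|^2\le16\log(2+G)$ contributes at most $C\eta$, by (6). Elsewhere $g^2\le(1+\varepsilon|g|)w\le C\exp(|v|^2/32)\,w$, and Cauchy–Schwarz applies. ∎

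Put $h=\beta(G)/\varepsilon$ and $\psi=\sqrt G\,\beta'(G)$. Since $\{G\}=\varepsilon^2q\sqrt{GG_*}+\varepsilon^4q^2/4$, equation (2) becomes
$$\mathcal Th=\alpha\,e\cdot v\,G\beta'(G)+\iint\Big(\psi\sqrt{G_*}\,q+\frac{\varepsilon^2}4\beta'(G)q^2\Big)BM_*\,dv_*d\omega.\tag8$$
Unless stated otherwise, $\beta$ is smooth, equals $z-1$ on $[0,2]$, and is constant on $[3,\infty)$. Put $\vartheta=G\beta'(G)-1-\beta(G)$. On $\{G\le2\}$ we have
$$h=g+\varepsilon g^2/4,\qquad \psi=1+\varepsilon g/2,\qquad\vartheta=0.$$
Everywhere,
$$|h|\le C|g|,\qquad|h-g|\le C\varepsilon w,\qquad|\vartheta|+|\psi-1|^2\le C\varepsilon^2w.\tag9$$

Let $\chi(v)=\chi_0(\varepsilon^{1/4}v)$, where $\chi_0\in C_c^\infty$ is radial, takes values in $[0,1]$, and equals $1$ near $0$. The fluid variable is
$$U=\Pi(\chi h),\qquad\text{and it satisfies }\ \|U\|^2\le C\mathcal H.$$

**Lemma 5.** The function $U$ is absolutely continuous in $H^{-3}$, and
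$$\partial_tU=-\varepsilon^{-1}AU+\tau^{-1/2}(KU+e)+R,\qquad\|R\|_{H^{-3}}\le C(1+\mathcal H+\mathcal D).\tag{10}$$
More precisely,
$$(R,\zeta)=\alpha(U,e\cdot\nabla_v\zeta)+\frac1\varepsilon\int\langle h(v\cdot\nabla\zeta)^\perp\rangle dx+\int\langle\!\langle\zeta q\,\Xi\rangle\!\rangle dx+(R_0,\zeta),\tag{11}$$
where $\|R_0\|_{H^{-3}}\le C\sqrt\varepsilon(1+\mathcal H+\mathcal D)$ and
$$\Xi=\Big(\chi\frac{\psi-1}\varepsilon-\frac12\Pi g\Big)+\frac12\big(\chi\psi g_*-(\Pi g)_*\big).$$
The last term of (3) equals $\int_0^t(\tau^{-1/2}(e,U)+\mathcal W)ds$, where
$$|\mathcal W|\le C\int|e|\big(\langle|v|g^21_{G>2}\rangle+\varepsilon N\big)dx\le C(1+\mathcal H+\sqrt{\mathcal D}).\tag{12}$$

*Proof.* Test (8) with $\varepsilon^{-1}\chi\zeta M$, where $\zeta\in C_c^\infty(\mathbb R^3;\mathcal N)$. The operator $K$ preserves $\mathcal N$-valued functions and annihilates $\chi M$. This gives the term $\tau^{-1/2}KU$. Splitting $v\cdot\nabla\zeta=A\zeta+(v\cdot\nabla\zeta)^\perp$ gives the acoustic term and the flux term.

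Since $G\beta'(G)=1+\varepsilon h+\vartheta$, the terms containing $e$ add up to
$$\int\Big(\tau^{-1/2}\langle\chi\zeta\,e\cdot v\,(1+\vartheta)\rangle+\alpha\langle h\,e\cdot\nabla_v(\chi\zeta)\rangle\Big)dx.$$
The collision symmetry gives $\langle\!\langle\zeta q\rangle\!\rangle=\langle\!\langle\zeta q(\Pi g+(\Pi g)_*)\rangle\!\rangle=0$. Hence
$$\varepsilon^{-1}\langle\!\langle\zeta\chi\psi\sqrt{G_*}\,q\rangle\!\rangle=\langle\!\langle\zeta q\,\Xi\rangle\!\rangle+\varepsilon^{-1}\langle\!\langle\zeta(\chi-1)q\rangle\!\rangle.$$

This proves (11), with $R_0$ consisting of three kinds of terms:

* terms with a factor $1-\chi$ or $\nabla\chi$, which gain any power of $\varepsilon$ from the Gaussian tails;
* the term containing $\vartheta$, whose density is at most $C\varepsilon\Upsilon\|\zeta\|_M$ by (9);
* the term $\frac\varepsilon4\langle\!\langle\chi\zeta\beta'(G)q^2\rangle\!\rangle$, which is at most $C\sqrt\varepsilon D^2\|\zeta\|_M$ in absolute value.

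Lemma 4 and (9) give $\varepsilon^{-1}|\langle h\varphi\rangle|\le C\Upsilon$ for each polynomial $\varphi\perp\mathcal N$. They also give $\langle\!\langle(1+|v|)^4\Xi^2\rangle\!\rangle\le C\Upsilon$. Since $D\sqrt\Upsilon\le D^2+\Upsilon$ and $H^3\subset H^1\cap W^{1,\infty}$, the bounds on $R$ and $R_0$ follow.

Finally, (12) follows from $|(G-1)/\varepsilon-h|\le C\varepsilon g^21_{G>2}$ and Lemma 4. ∎

## 3. Compactness and fluxes

In this section we consider any sequence $\varepsilon\to0$ of fields and solutions with
$$\sup_{[0,T]}\mathcal H+\int_0^T\mathcal D\le\Lambda.\tag{13}$$
Because the sequence is arbitrary, all limits below are uniform over fields and solutions satisfying these bounds.

Extend $g$, $h$ and $m$ by zero outside $[0,T]$. Let $J_n=1_{|\nabla_x|\le n}$. The flow $\Phi_s(t,x,v)=(t+\varepsilon s,x_s,v_s)$ of $\mathcal T$ preserves Lebesgue measure, and $\big||v_s|-|v|\big|\le C|s|$.

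**Lemma 6 (velocity averaging).** Consider a family of functions $f$, each with its own $\varepsilon$ and $m$, that is bounded in $L^2(dt\,dx\,Mdv)$. Suppose that, for every ball $O$,
$$\|f\circ\Phi_s-f\|_{L^2(\mathbb R\times\mathbb R^3\times O)}\to0\quad\text{as }s\to0,\text{ uniformly in the family.}\tag{14}$$
Then, for each $\varphi\in L^2(Mdv)$, we have $\|(1-J_n)\langle\varphi f\rangle\|_{L^2_{t,x}}\to0$ uniformly as $n\to\infty$.

*Proof.* By density we may assume $\varphi_0=\varphi M\in C_c^\infty(O)$. Let $y(t,x)$ be smooth, with $\|y\|_{L^2}=1$ and $J_ny=0$. Write $y=\operatorname{div}_xY$ with $\|Y\|_{L^2}\le1/n$.

The fields are bounded in $C^2_x$. For $v\in O$ and small $s$, the variational equations therefore give
$$\partial_vx_s=sI+O(s^2),\qquad|\partial_v^2x_s|\le C|s|,\qquad|\partial_vv_s|\le C.$$
So $(\partial_vx_s)^{-1}$ and its $v$-derivative are bounded by $C/|s|$. Use this matrix to express $(\operatorname{div}Y)(t+\varepsilon s,x_s)$ through $v$-derivatives of $Y(t+\varepsilon s,x_s)$, and integrate by parts in $v$. This gives
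$$\Big|\int\big((y\varphi_0)\circ\Phi_s\big)\,y\varphi_0\Big|\le\frac C{|s|}\int_{v\in O}|y|\,|Y\circ\Phi_s|\le\frac C{n|s|}.$$

For small $\delta$, the average $\bar y=\delta^{-1}\int_0^\delta(y\varphi_0)\circ\Phi_s\,ds$ thus satisfies
$$\|\bar y\|_{L^2}^2\le C\delta^{-2}\iint_{[0,\delta]^2}\min\Big(1,\frac1{n|s-s'|}\Big)ds\,ds'\le C(n\delta)^{-1/2}.$$
Its velocity support is bounded. Therefore
$$\Big|\int fy\varphi_0\Big|\le C(n\delta)^{-1/4}+C\sup_{|s|\le\delta}\|f\circ\Phi_s-f\|_{L^2(v\in O)}.$$
Take the supremum over $y$, let $n\to\infty$, and then let $\delta\to0$. ∎

**Lemma 7 (nonlinear compactness).** Under (13), the functions $g^\perp$, $g-U$ and $h-U$ tend to $0$ in $L^2(dt\,dx\,Mdv)$. Moreover,
$$\iint\Big(\langle g^2\min(1,\varepsilon|g|)\rangle+N^2\min(1,\varepsilon N)\Big)dx\,dt\to0,\tag{15}$$
$$\lim_{n\to\infty}\limsup_{\varepsilon\to0}\|(1-J_n)U\|_{L^2_{t,x}}=0.\tag{16}$$

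*Proof.* **Step 1: $g$ satisfies (14).** Let $f=\beta(G)/\varepsilon$, where $\beta$ is any admissible renormalization with $\beta(1)=0$. Then $|f|\le C\min(|g|,1/\varepsilon)$.

Insert $\sqrt{G_*}=1+\varepsilon g_*/2$ in (8). On a velocity ball, the terms linear in $e$ and $q$ have $L^2_v$ norm at most
$$C(|e|+D+\varepsilon D\sqrt\Upsilon)\le C(|e|+D)+C\varepsilon(\eta+D^2).$$
The $q^2$ term has $L^1_v$ norm at most $C\varepsilon^2D^2$. Thus, locally in $v$, we can write $\mathcal Tf=f_1+f_2$ with $\|f_1\|_{L^2}\le C$ and $\|f_2\|_{L^1}\le C\varepsilon$. Integration along the flow gives
$$\|f\circ\Phi_s-f\|^2_{L^2(v\in O)}\le C|s|\Big(\|f\|_{L^2}\|f_1\|_{L^2}+\|f\|_\infty\|f_2\|_{L^1}+\varepsilon\Lambda\Big)\le C_\beta|s|.$$
The norms on the right are taken over a larger velocity ball. The term $\varepsilon\Lambda$ accounts for times within $\varepsilon|s|$ of $0$ or $T$.

For large $\ell$, choose a nondecreasing $\beta$ that equals $2(\sqrt z-1)$ on $[1/\ell,\ell]$ and satisfies $|\beta(z)|\le2|\sqrt z-1|$. By (6), $\|f-g\|_M^2\le C\eta/\log\ell$. Hence $g$ satisfies (14), and so does $|g|$.

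**Step 2: large fluctuations carry no energy.** Fix $\delta>0$ and let $E=\{(t,x):\varepsilon N>\delta\}$. Then $|E|\le C\varepsilon^2/\delta^2$. By (13) and Bernstein's inequality, $|J_n\langle|g|\rangle|\le C_n$. So Lemma 6, applied to $|g|$, gives $\|\langle|g|\rangle\|_{L^2(E)}\to0$.

Split the velocity integral according to whether $G\le\ell$. On $E$ this gives
$$N^2\le\frac{2\sqrt\ell}\varepsilon\langle|g|\rangle+\frac{C\eta}{\log\ell}\le\frac{2\sqrt\ell}\delta N\langle|g|\rangle+\frac{C\eta}{\log\ell}.$$
Integrate over $E$, let $\varepsilon\to0$, and then let $\ell\to\infty$. We obtain $\iint_EN^2\to0$.

**Step 3: conclusion.** Outside $E$, Lemma 4 gives $\|g^\perp\|_M\le C(\delta N+\varepsilon D)$. Since $\delta$ is arbitrary, $g^\perp\to0$, and the second term of (15) tends to zero.

By Lemma 6, $\lim_n\limsup_\varepsilon\|g-J_n\Pi g\|_{L^2}=0$. For fixed $n$, the function $J_n\Pi g$ is bounded in $L^3(dt\,dx\,Mdv)$. The inequality
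$$g^2\min(1,\varepsilon|g|)\le C\big(\varepsilon|J_n\Pi g|^3+|g-J_n\Pi g|^2\big)$$
completes the proof of (15). Now (9) gives $h-g\to0$ in $L^2$, and the remaining claims follow. ∎

**Proposition 8.** Assume (13). Let $\zeta$ be a fixed element of $H^3$, or $J_nU$, or $QJ_nU$, with $n$ fixed. Uniformly in $t\le T$,
$$\int_0^t(R,\zeta)=\int_0^t\big(\alpha(U,e\cdot\nabla_v\zeta)+\mathcal B(U,\zeta)-\mathcal E(U,\zeta)\big)+o(1),\tag{17}$$
$$\int_0^t\mathcal D\ge\int_0^t\mathcal E(J_nU,J_nU)-o(1).\tag{18}$$
Moreover, $\mathcal W$ and $(\frac12\|U\|^2-\mathcal H)_+$ tend to $0$ in $L^1(0,T)$.

*Proof.* Let $\mathsf X=(L^1+L^2)((0,T)\times\mathbb R^3)$. Both $\Upsilon$ and $D^2$ are bounded in $\mathsf X$, while $\zeta$ and $\nabla\zeta$ are bounded in its dual.

We use one rule repeatedly. If $f_1\ge0$ is bounded in $\mathsf X$ and $f_2\ge0$ tends to zero in $\mathsf X$, then $\sqrt{f_1f_2}\to0$ in $\mathsf X$. This follows from $\sqrt{f_1f_2}\le\delta f_1+f_2/\delta$.

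The following four quantities tend to zero in $\mathsf X$:
$$\begin{gathered}\langle(1+|v|)|g^\perp|^2\rangle,\qquad\langle|v|g^21_{G>2}\rangle,\\
\Big\langle(1+|v|)^3\Big|\frac{h-g}\varepsilon-\frac{(\Pi g)^2}4\Big|\Big\rangle,\qquad\Big\langle(1+|v|)^5\Big|\chi\frac{\psi-1}\varepsilon-\frac{\Pi g}2\Big|^2\Big\rangle.\end{gathered}\tag{19}$$
Indeed, without the weights they tend to zero in $L^1$, by Lemma 7 and the formulas on $\{G\le2\}$. With the weights squared they are at most $C\Upsilon$, by Lemma 4 and (9). Apply Cauchy–Schwarz in $v$ and the rule.

The claim about $\mathcal W$ now follows from (12). The claim about $\mathcal H$ follows from Lemma 7 and the inequality $\eta\ge\frac12N^2-C\langle g^2\min(1,\varepsilon|g|)\rangle$.

**Conservation defect.** Write $\chi\psi g_*-(\Pi g)_*=\chi\psi g_*^\perp+(\chi\psi-1)(\Pi g)_*$. We have $\langle(1+|v|)^5|\chi\psi-1|^2\rangle\le C\min(1,\varepsilon+\varepsilon N)$. So (15) and (19) give $\langle\!\langle(1+|v|)^4\Xi^2\rangle\!\rangle\to0$ in $\mathsf X$. By the rule, the third term of (11) tends to zero in $L^1(0,T)$.

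**Convective flux.** Let $\varphi\perp\mathcal N$ be a polynomial of degree at most three. By (6),
$$\varepsilon^{-1}\langle\varphi g\rangle=-\varepsilon^{-1}\langle\!\langle\hat\varphi[g]\rangle\!\rangle=-\langle\!\langle\hat\varphi q\rangle\!\rangle+\tfrac12\langle\!\langle\hat\varphi\{g\}\rangle\!\rangle.$$
We may replace $\{g\}$ by $\{\Pi g\}$, because
$$\|\{g\}-\{\Pi g\}\|_{L^2(\mu)}^2\le C\Upsilon\langle(1+|v|)|g^\perp|^2\rangle.$$
Since $[\Pi g]=0$, we have $\{\Pi g\}=-\frac12[(\Pi g)^2]$. The last term therefore contributes $\frac14\langle\varphi(\Pi g)^2\rangle$. By (19), $\varepsilon^{-1}\langle\varphi(h-g)\rangle$ contributes the same amount. Hence
$$\varepsilon^{-1}\langle\varphi h\rangle=\tfrac12\langle\varphi U^2\rangle-\langle\!\langle\hat\varphi q\rangle\!\rangle+o(1)\quad\text{in }\mathsf X.\tag{20}$$

**Viscous flux.** Let $y$ be a component of $\nabla\zeta$. It is bounded in $L^\infty_tH^2_x$. By (10), $\varepsilon\partial_ty$ is the sum of a term bounded in $L^2_{t,x}$ and a term of size $O(\varepsilon)$ in $L^1_tL^2_x$. We claim that
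$$\int_0^t\!\!\int y\langle\!\langle\phi q\rangle\!\rangle=-\int_0^t\!\!\int\nabla y\cdot\langle v\phi U\rangle+o(1)\tag{21}$$
for every $\phi(v)\perp\mathcal N$ with $\langle\!\langle\phi^2\rangle\!\rangle<\infty$.

Both integrals are bounded by $C\langle\!\langle\phi^2\rangle\!\rangle^{1/2}$, so we may assume $\phi\in C_c^\infty\cap\mathcal N^\perp$. Test (8) with $y\phi M$. The right side gives $\iint y\langle\!\langle\phi q\rangle\!\rangle+O(\varepsilon)$, by $\langle v\phi\rangle=0$, (9) and Lemma 4. On the left, the boundary terms and the term containing $e$ are $O(\varepsilon)$. What remains is
$$-\iint\Big(\nabla y\cdot\langle v\phi h\rangle+(\varepsilon\partial_ty+\alpha a\cdot\nabla y)\langle\phi h\rangle+\alpha y\langle h\,(v\times b)\cdot\nabla_v\phi\rangle\Big).$$
Both $\phi$ and $(v\times b)\cdot\nabla_v\phi$ are orthogonal to $\mathcal N$. Also $h-U\to0$ in $L^2$, and $h$ is bounded in $L^\infty_tL^2$. This proves (21).

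Equations (11), (20) and (21) give (17). For (18), take $\varphi=(v\cdot\nabla J_nU)^\perp$. Expanding $\langle\!\langle(q+[\hat\varphi])^2\rangle\!\rangle\ge0$ gives
$$\tfrac14D^2\ge2\langle\!\langle\hat\varphi q\rangle\!\rangle-\langle\varphi\hat\varphi\rangle.$$
Integrate, and use (21) together with $\mathcal E(U,J_nU)=\mathcal E(J_nU,J_nU)$. ∎

## 4. Averaging the noise

We now work under the assumptions of Theorem 2. Put
$$V^\varepsilon=PU,\qquad Z=QJ_nU,\qquad S_r=S(r\tau/\varepsilon),\qquad\Lambda_\varepsilon=1+\sup_{[0,T+1]}\mathcal H+\int_0^{T+1}\mathcal D.$$
From here on, $o(1)$ denotes a process that tends to zero in probability, uniformly on $[0,T]$. Bounds on terms involving $m_k$ carry a factor $\|m_k\|_{H^4}$, which justifies all summations over $k$ and $l$.

### 4.1 Correctors and the entropy bound

Let $\mathcal P_j$ be the space of continuous polynomials of degree at most two on $H^{-j}$, with its natural norm $|\cdot|_j$. Composition with $S(s)$ preserves this norm. For $\Theta\in\mathcal P_3$ and bounded $f$ with $\pi(f)=0$, define
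$$\Psi(U,\cdot)=\int_0^\infty(p_rf)\,\Theta(S_rU)\,dr.$$
Below, a prime denotes the gradient in $U$. Differentiating the integrand in $r$ gives
$$\mathcal G\Psi-\frac\tau\varepsilon(\Psi',AU)=-f\,\Theta(U).$$
Apply the chain rule to $\Psi(U,X^\varepsilon)$ using (10), and compensate the jumps. This gives
$$\frac1{\sqrt\tau}\int_0^tf(X^\varepsilon)\Theta(U)=\mathcal M(t)+\sum_l\int_0^tz_l(X^\varepsilon)(\Psi',\sigma_l(U))-\sqrt\tau\,\Psi\Big|_0^t+\sqrt\tau\int_0^t(\Psi',R).\tag{22}$$
Here $\mathcal M$ is $\sqrt\tau$ times the compensated sum of the jumps of $\Psi(U,X^\varepsilon)$. Its predictable bracket is at most $C\int_0^t\|\Psi(U,\cdot)\|_\infty^2ds$.

For fixed $\varepsilon$, (3), (7) and Gronwall's lemma give a deterministic bound on $\Lambda_\varepsilon$. So $\mathcal M$ is a square-integrable martingale.

**Lemma 9.** For small $\varepsilon$ we have $\mathbb E\Lambda_\varepsilon^2\le C$. Moreover,
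$$\mathbb E\sup_{t\le T}\Big|\int_0^tf(X^\varepsilon)\Theta(U)\,ds\Big|\le C\sqrt\tau\,\|f\|_\infty|\Theta|_3.\tag{23}$$

*Proof.* In (3), use (12) and then (22) with $f=z_k$ and $\Theta=(e_k,\cdot)$. After summation over $k$, the terms other than the martingale are at most
$$C+C\int_0^t(1+\mathcal H+\sqrt{\mathcal D})+C\sqrt\tau\Big(\mathcal H(t)+\int_0^t\mathcal D\Big).$$
For small $\tau$ it follows that
$$\mathcal H(t)+\int_0^t\mathcal D\le C+C\int_0^t\mathcal H+C|\mathcal M(t)|,$$
where $\mathcal M$ has bracket at most $C\int_0^t\mathcal H$. Doob's inequality and Gronwall's lemma give the first claim.

For general $\Theta$, the bracket in (22) is at most $C\|f\|_\infty^2|\Theta|_3^2\Lambda_\varepsilon^2$. The other terms on the right are at most $C\|f\|_\infty|\Theta|_3\Lambda_\varepsilon^{3/2}$. This gives (23). ∎

The limits in Section 3 are uniform under (13). By Lemma 9, they therefore hold in probability.

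Let $\bar z_k=\int_0^\infty p_rz_k\,dr$. Taking $\Theta=1$ in (22) defines martingales $W_k^\varepsilon$ with
$$\tau^{-1/2}z_k(X^\varepsilon)\,dt=dW_k^\varepsilon-\sqrt\tau\,d\bar z_k(X^\varepsilon).\tag{24}$$
Their jumps are $O(\sqrt\tau)$. The bracket of $W_k^\varepsilon$ and $W_l^\varepsilon$ has the bounded density
$$\big(\mathcal G(\bar z_k\bar z_l)+\bar z_kz_l+\bar z_lz_k\big)(X^\varepsilon),$$
whose mean is $\Gamma_{kl}$. By (23), this bracket converges to $\Gamma_{kl}t$.

### 4.2 Decay of sound

Write $\|\cdot\|_\flat$ for the norm of $L^2+L^\infty$.

**Lemma 10.** For each fixed $n$,
$$\sup_{r\in\mathbb R}\mathbb E\int_0^T\big(\|S(r)Z\|_{W^{1,\infty}}+\|S(r)QU\|_\flat\big)dt\to0,\qquad\int_0^t\mathcal E(Z,J_nV^\varepsilon)=o(1).$$

*Proof.* We first show that $U$ evolves freely on the acoustic time scale. For each $\ell$,
$$\sup_{0\le s\le\ell}\mathbb E\int_0^T\|J_n(U(t+\varepsilon s)-S(s)U(t))\|\,dt\to0.\tag{25}$$
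Use Duhamel's formula in (10). The term $R$ contributes $O(\varepsilon)$. The $k$-th noise term is
$$\int_t^{t+\varepsilon s}\tau^{-1/2}z_k(X^\varepsilon_{t'})\,Y(t')\,dt',\qquad Y(t')=S\Big(s-\frac{t'-t}\varepsilon\Big)J_n\sigma_k(U(t')).$$
The process $Y$ is adapted. By (10) and the boundedness of $\alpha$, its supremum and total variation in $L^2$ over this interval are at most $C_{n,\ell}\Lambda_\varepsilon$. Insert (24). The stochastic integral has mean norm $O(\sqrt\varepsilon)$, by Itô's isometry. The other term has mean norm $O(\sqrt\tau)$, by integration by parts. This proves (25).

Strichartz's estimate [S] states that $\|\exp(is|\nabla|)f\|_{L^4(\mathbb R\times\mathbb R^3)}\le C\|f\|_{\dot H^{1/2}}$. With Bernstein's and Hölder's inequalities, it gives
$$\frac1\ell\int_0^\ell\|S(r+s)Z(t)\|_{W^{1,\infty}}ds\le C_n\ell^{-1/4}\|U(t)\|,$$
uniformly in $r$. Shift $t$ by $\varepsilon s$ in $\mathbb E\int_0^T\|S(r)Z\|_{W^{1,\infty}}dt$, use (25), and average over $s\in[0,\ell]$. The upper limit is at most $C_n\ell^{-1/4}$, and $\ell$ is arbitrary. The claim for $QU$ then follows from (16) and Lemma 9.

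The same shift and average replace $Z$ in $\int_0^t\mathcal E(Z,J_nV^\varepsilon)$ by $\bar Z=\ell^{-1}\int_0^\ell S(s)Z\,ds$, up to $o(1)$. By Plancherel's theorem, $\|\nabla\bar Z\|\le C\|Z\|/\ell$. This proves the last claim. ∎

### 4.3 The averaging formula

**Proposition 11.** Let $\Theta\in\mathcal P_4$. Suppose that the linear part of $U\mapsto\Theta'(U)$ is compact from $L^2$ to $H^1$. Then
$$\frac1{\sqrt\tau}\int_0^tz_k(X^\varepsilon)\Theta(U)=\int_0^t\Theta(V^\varepsilon)dW_k^\varepsilon+\sum_l\int_0^t\!\!\int_0^\infty c_{kl}(r)\big(\Theta'(V^\varepsilon),S_r\sigma_l(V^\varepsilon)\big)dr\,ds+o(1).$$

*Proof.* Use (22) with $f=z_k$. The last two terms are $o(1)$. The drift has density
$$\sum_l\int_0^\infty(z_l\,p_rz_k)(X^\varepsilon)\,\Theta_{l,r}(U)\,dr,\qquad\Theta_{l,r}(U)=(\Theta'(S_rU),S_r\sigma_l(U)).$$
We have $|\Theta_{l,r}|_3\le C|\Theta|_4\|m_l\|_{H^4}$. The function $z_l\,p_rz_k$ has mean $c_{kl}(r)$ and is bounded by $C\exp(-r/C)$. So (23) lets us replace it by its mean.

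On a ball of $L^2$, the maps $\Theta$ and $\Theta'$ (the latter with values in $H^1$) are uniformly continuous for the weak topology. Hence, for each $\delta>0$ and all $Y_1,Y_2$ in that ball,
$$|\Theta(Y_1)-\Theta(Y_2)|+\|\Theta'(Y_1)-\Theta'(Y_2)\|_{H^1}\le\delta+C_\delta\|Y_1-Y_2\|_\flat.$$
Also $S_rU-V^\varepsilon=S_rQU$ and $\|K_lQU\|_{H^{-1}}\le C\|m_l\|_{H^4}\|QU\|_\flat$. By Lemmas 9 and 10, we may replace $\Theta_{l,r}(U)$ by $(\Theta'(V^\varepsilon),S_r\sigma_l(V^\varepsilon))$.

Finally, the martingale $\mathcal M-\int\Theta(V^\varepsilon)dW_k^\varepsilon$ has bracket at most
$$C\int_0^T\!\!\int_0^\infty\exp(-r/C)\,|\Theta(S_rU)-\Theta(V^\varepsilon)|^2dr\,dt.$$
This tends to zero in probability for the same reason. Lenglart's inequality completes the proof. ∎

## 5. Proof of Theorem 2 and Corollary 3

**Step 1: an approximate equation.** We have $U(0)\rightharpoonup U_0$. Indeed, $|\chi h-g|\le C|g|\big(1-\chi+\min(1,\varepsilon|g|)\big)$, and the last factor is bounded and tends to zero locally in measure.

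Test (10) with $\zeta=P\zeta\in H^5$, so that the acoustic term vanishes. Apply (17), and remove the term $\alpha(U,e\cdot\nabla_v\zeta)$ by (23). Lemma 10 lets us replace $U$ by $V^\varepsilon$ in $\mathcal B$ and $\mathcal E$. Then apply Proposition 11 with $\Theta=(\sigma_k(\cdot),\zeta)$. The result is
$$\begin{aligned}(V^\varepsilon(t),\zeta)={}&(U_0,\zeta)+\int_0^t\big(\mathcal B(V^\varepsilon,\zeta)-\mathcal E(V^\varepsilon,\zeta)+(\mathcal I_{\tau/\varepsilon}(V^\varepsilon),\zeta)\big)\\&+\sum_k\int_0^t(\sigma_k(V^\varepsilon),\zeta)dW_k^\varepsilon+o(1).\end{aligned}\tag{26}$$

**Step 2: tightness.** The drift in (26) and the bracket of its martingale are Lipschitz in time, with constant $C_\zeta\Lambda_\varepsilon$. The jumps of the martingale are at most $C_\zeta\sqrt{\tau\Lambda_\varepsilon}$. By [JS, VI.3.26 and VI.4.13], $(V^\varepsilon,\zeta)$ and $W^\varepsilon_k$ are tight, with continuous limits.

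Use a countable dense family of test functions $\zeta$, and the bound $\|V^\varepsilon\|^2\le C\Lambda_\varepsilon$. It follows that $V^\varepsilon$ is tight in $C([0,T];H^{-1}_{loc})$. Pass to a subsequence along which $(V^\varepsilon,W^\varepsilon,\Lambda_\varepsilon)$ converges in law.

The martingales $W_k^\varepsilon$, and $W_k^\varepsilon W_l^\varepsilon$ minus its bracket, are bounded in $L^2$. Their limits $W_k$ and $W_kW_l-\Gamma_{kl}t$ are therefore martingales for the filtration of $(V,W)$. Lévy's theorem gives assertion 1, and (24) gives the convergence of the integrated noise. By [KP, Theorem 2.2], the stochastic integrals in (26), and the integrals $\int(e_k,V^\varepsilon)dW^\varepsilon_k$, converge jointly with these variables to the corresponding Itô integrals.

**Step 3: identification.** By Skorokhod's theorem we may assume that all these variables converge almost surely. Then $V^\varepsilon\to V$ weakly in $L^2$, uniformly in time, so $J_nV^\varepsilon\to J_nV$ locally uniformly. By (16), $V^\varepsilon\to V$ in probability in $L^2(0,T;L^2_{loc})$.

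The functions $\nabla\zeta$, $a_l$ and $b_l$ vanish at infinity. Hence $\mathcal B(V^\varepsilon,\zeta)\to\mathcal B(V,\zeta)$ in $L^1(0,T)$, and
$$\sigma_l(V^\varepsilon)\to\sigma_l(V)\quad\text{in }L^2(0,T;H^{-1}).\tag{27}$$
For $r>0$, we have $S_r\to S(\lambda r)$ in the weak operator topology. When $\lambda=\infty$ this is the Riemann–Lebesgue lemma. So (26) converges to (4).

On the original probability space,
$$\frac{G-1}\varepsilon-V^\varepsilon=(g-U)+QU+\frac\varepsilon4g^2.$$
By Lemmas 4, 7 and 10, the right side tends to zero in probability in the space stated in the theorem. This proves the convergence of the kinetic fluctuation.

By (18) and Lemma 10, $\int_0^T\mathcal E(J_nV^\varepsilon,J_nV^\varepsilon)\le\Lambda_\varepsilon+o(1)$. Lower semicontinuity and Fatou's lemma give assertion 2.

**Step 4: the energy inequality.** Sound vanishes locally but carries energy. We compute this energy and subtract it from the entropy. By (10),
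$$\frac d{dt}\tfrac12\|Z\|^2=\tau^{-1/2}\sum_kz_k(X^\varepsilon)\Theta_k(U)+(R,Z),\qquad\Theta_k(U)=(\sigma_k(U),QJ_nU).$$
The operators $K_kJ_n$ and $J_nK_k$ are Hilbert–Schmidt from $L^2$ to $H^1$, so Proposition 11 applies to $\Theta_k$. We have $\Theta_k(V^\varepsilon)=0$ and $\Theta_k'(V^\varepsilon)=QJ_n\sigma_k(V^\varepsilon)$.

In (17) with $\zeta=Z$, the first two terms are at most $C\Lambda_\varepsilon\|Z\|_{W^{1,\infty}}$. They vanish by Lemma 10. Thus
$$\tfrac12\|Z(t)\|^2+\int_0^t\mathcal E(U,Z)=\tfrac12\|Z(0)\|^2+\sum_{k,l}\int_0^t\!\!\int_0^\infty c_{kl}\big(QJ_n\sigma_k(V^\varepsilon),S_r\sigma_l(V^\varepsilon)\big)+o(1).\tag{28}$$

Next, $\|U\|^2\ge\|V^\varepsilon\|^2+\|Z\|^2$, and
$$\mathcal E(J_nU,J_nU)=\mathcal E(J_nV^\varepsilon,J_nV^\varepsilon)+\mathcal E(U,Z)+\mathcal E(Z,J_nV^\varepsilon).$$
The integral of the last term is $o(1)$, by Lemma 10. Bound the left side of (3) from below by Proposition 8. On its right side, use Proposition 11 with $\Theta=(e_k,\cdot)$. Subtracting (28) gives
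$$\begin{aligned}\tfrac12\|V^\varepsilon(t)\|^2+\int_0^t\mathcal E(J_nV^\varepsilon,J_nV^\varepsilon)\le{}&E_0-\tfrac12\|Z(0)\|^2+\sum_k\int_0^t(e_k,V^\varepsilon)dW_k^\varepsilon\\&+\sum_{k,l}\int_0^t\!\!\int_0^\infty c_{kl}\big(e_k-QJ_n\sigma_k(V^\varepsilon),S_r\sigma_l(V^\varepsilon)\big),\end{aligned}$$
up to an error that tends to zero in $L^1(0,T)$ in probability.

Let $\varepsilon\to0$, using (27), lower semicontinuity and $\liminf\|Z(0)\|\ge\|QJ_nU_0\|$. Then let $n\to\infty$, using $V\in L^2_tH^1_x$. The last integrand becomes
$$\sum_{k,l}\int_0^\infty c_{kl}\big(e_k-Q\sigma_k(V),S(\lambda r)\sigma_l(V)\big)dr=(\mathcal I_\lambda(V),V)+\tfrac12\sum_{k,l}\Gamma_{kl}(P\sigma_k(V),P\sigma_l(V)).$$
The equality holds because $e_k-Q\sigma_k(V)=P\sigma_k(V)-K_kV$.

This proves (5) for almost every $t$. Its left side is lower semicontinuous in $t$ and its right side is continuous, so it holds for every $t$. Theorem 2 is proved. ∎

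**Proof of Corollary 3.** We follow the Prodi–Serrin argument. Mollify in $x$, apply Itô's formula to $(V,\tilde V)$ and $\|\tilde V\|^2$, and remove the mollifier. The noise terms pass to the limit because $\sigma_k:H^1\to L^2$ and $\mathcal I_\lambda:H^1\to H^{-1}$ are continuous affine maps. The convective terms do so because they are products of factors in $L^4_tL^3_x$, $L^2_tL^2_x$ and $L^4_tL^6_x$.

Combine the two identities with (5). The stochastic integrals cancel by skew-symmetry of $K_k$. For $Y=V-\tilde V$ we get
$$\tfrac12\|Y(t)\|^2+\int_0^t\Big(\mathcal E(Y,Y)+\sum_{k,l}\int_0^\infty c_{kl}(S(\lambda r)QK_lY,QK_kY)dr\Big)\le C\int_0^t\|Y\|^{\frac12}\|\nabla Y\|^{\frac32}\|\tilde V\|_{L^6}.$$
The double sum vanishes if $\lambda=\infty$. Otherwise, for fixed $Y$, it equals
$$\lim_{\ell\to\infty}\frac1{2\ell}\,\mathbb E\Big\|\sum_k\int_0^\ell z_k(X_s)S(-\lambda s)QK_kY\,ds\Big\|^2\ge0.$$
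Young's inequality and Gronwall's lemma give $Y=0$. ∎

## 6. Proof of Theorem 1

We adapt the construction of DiPerna and Lions [DL, L], using Lemma 6 as the averaging lemma. Here $\varepsilon$ and $\tau$ are fixed, and constants may depend on them. Suppose first that $m$ does not depend on time.

**Approximation.** Replace $e$ by $e_j=\chi_0(x/j)e$. Truncate $G(0)$ to $[1/j,j]$ on $\{|x|+|v|\le j\}$, and replace it by $1$ elsewhere. Multiply $B$ by the symmetric factor
$$\varpi_j=1_{|x|^2+|v|^2+|v_*|^2\le j^2}\big(1+(G+G_*+G'+G'_*)/j\big)^{-2}.$$
Write the resulting operator as gain minus loss, $\mathcal C_j=\mathcal C_j^+-\mathcal C_j^-$. On nonnegative functions it is compactly supported, bounded, globally Lipschitz in $L^\infty$, and at least $-C_jG$.

Iteration along characteristics gives a global solution $G_j$. It is locally bounded above and away from zero, and $MG_j\le C_{j,T}\exp(-|v|^2/3)$. Along characteristics,
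$$\mathcal T\big(M(G_j\log G_j-G_j+1)\big)=\varepsilon\alpha\,e_j\cdot v\,M(G_j-1)+\varepsilon^{-1}M\mathcal C_j\log G_j.$$
Integration gives the entropy identity, and hence (3) with kernel $\varpi_jB$. By (7), the entropy and the usual logarithmic entropy production are bounded uniformly in $j$. Thus, for every $\ell>1$,
$$\mathcal C_j^+\le\ell\,\mathcal C_j^-+\frac{d_j}{\log\ell},\qquad\mathcal C_j^-\le C(1+|v|)\rho_jG_j,\qquad\rho_j=\langle(1+|v|)G_j\rangle,\tag{29}$$
where $d_j\ge0$ is bounded in $L^1_{loc}$. By the entropy bound, a subsequence of $G_j$ converges weakly to some $G$ in $L^1_{loc}(dt\,dx;L^1((1+|v|)Mdv))$.

**Strong convergence of averages.** Let $\beta_\delta(z)=z/(1+\delta z)$. By (29), the sequences $\beta_\delta'(G_j)\mathcal C_j^\pm$ are weakly relatively compact in $L^1_{loc}$. So $\beta_\delta(G_j)$ is bounded, and $\mathcal T\beta_\delta(G_j)$ is bounded in $L^1_{loc}$. After a cutoff in $(t,x)$, it satisfies (14).

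Lemma 6 gives compactness in $x$ of its averages against $C_c^\infty$ functions of $v$. The equation bounds their time derivatives in $L^1_tW^{-1,1}_{loc}$. These averages are therefore relatively compact in $L^1_{loc}$. Moreover, $\beta_\delta(G_j)-G_j\to0$ in $L^1_{loc}$ as $\delta\to0$, uniformly in $j$. Hence
$$\langle\varphi G_j\rangle\to\langle\varphi G\rangle\quad\text{in }L^1_{loc}\qquad\text{whenever }|\varphi|\le C(1+|v|).$$
In particular, $\rho_j\to\rho:=\langle(1+|v|)G\rangle$.

**Products and the entropy inequality.** For each $\gamma>0$,
$$\frac{\varpi_jG_jG_{j*}}{1+\gamma\rho_j}\rightharpoonup\frac{GG_*}{1+\gamma\rho}\quad\text{in }L^1_{loc}(dt\,dx;L^1(\mu)).\tag{30}$$
Indeed, the region $G_j>\ell$ contributes at most $C_\gamma\int\langle(1+|v|)G_j1_{G_j>\ell}\rangle$, and likewise for $G_{j*}$. So the sequence is equi-integrable. Since $\varpi_j\to1$ in measure, tensor-product test functions identify the limit. By symmetry, (30) also holds for $G'G'_*$.

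The function $(y,y')\mapsto(\sqrt y-\sqrt{y'})^2$ is convex and homogeneous of degree one. Applying (30) and letting $\gamma\to0$ shows that $\int\mathcal D$ is lower semicontinuous along our sequence. The entropy is lower semicontinuous by convexity. The last term of (3) converges, since (7) controls its spatial tails. Thus $G$ satisfies (3) for almost every $t$.

**The equation.** Along a sequence $\delta\downarrow0$, let $G_\delta$, $H_\delta$ and $\mathcal C_\delta^\pm$ be weak limits in $j$ of $\beta_\delta(G_j)$, $G_j\beta_\delta'(G_j)$ and $\beta'_\delta(G_j)\mathcal C_j^\pm$. Passing to the limit in $j$ and then using the chain rule gives
$$\mathcal T\log(1+G_\delta)=\frac{\varepsilon\alpha\,e\cdot v\,H_\delta+\varepsilon^{-1}(\mathcal C_\delta^+-\mathcal C_\delta^-)}{1+G_\delta}.\tag{31}$$
As $\delta\downarrow0$, we have $G_\delta\uparrow G$ and $H_\delta\uparrow G$. By (30), $\mathcal C_j^\pm/(1+\rho_j)$ is equi-integrable, with weak limit $\mathcal C^\pm(G)/(1+\rho)$. Also $\beta_\delta'(G_j)\to1$ in measure, uniformly in $j$. Hence $\mathcal C_\delta^\pm\uparrow\mathcal C^\pm(G)$.

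We have $H_\delta\le G_\delta$, and (29) gives
$$\mathcal C_\delta^-\le C(1+|v|)\rho\,G_\delta,\qquad\mathcal C_\delta^+\le2\mathcal C_\delta^-+\bar d.$$
Here $\bar d\in L^1_{loc}$ is the absolutely continuous part of a weak-$*$ limit of $d_j/\log2$. So dominated convergence applies in (31). It yields the renormalized equation for $\log(1+G)$, with the prescribed initial value and a right side in $L^1_{loc}$.

The chain rule along characteristics now gives (2). Together with the entropy bound, the equation also gives $F\in C([0,\infty);L^1_{loc})$. Fatou's lemma extends (3) to every $t$.

**Adaptedness.** Consider the triples $(m,F(0),F)$ in which $F$ is a renormalized solution for the time-independent field $m$. They form a Borel subset of a Polish space, because it suffices to check countably many renormalizations, test functions and times. The Jankov–von Neumann theorem [K, 18.1] gives a universally measurable choice of $F$ as a function of $(m,F(0))$.

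Apply this choice successively between the jumps of $X^\varepsilon$, which are finitely many on bounded intervals. The inequalities (3) add up. The resulting solution is adapted to the completed filtration of $X^\varepsilon$. ∎
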